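\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cf}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Every Countable Group is $L^2$-Subgroup Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the augmentation ideal of any countable group, the $L^2$-closure of the left ideal of a subgroup is shown to be the left ideal of a subgroup. For a group acting on a tree with finite edge stabilizers and arbitrary vertex stabilizers, the same method shows that compressed subgroups are inert.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group and let $k$ be a subfield of $\C$. Write $\cn(G)$ for the group von Neumann algebra and $\cu(G)$ for its algebra of affiliated operators. There are inclusions of left $kG$-modules
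\[
kG\subseteq \cn(G)\subseteq \ell^2(G)\subseteq \cu(G).
\]
If $N$ is a submodule of a left $kG$-module $M$, the {\it $L^2$-closure} of $N$ in $M$ is the intersection of the kernels of all homomorphisms $M\to\cu(G)$ that vanish on $N$. When $M$ is finitely generated, this is the largest submodule $N'\supseteq N$ for which $\cu(G)\otimes_{kG}M/N'$ and $\cu(G)\otimes_{kG}M/N$ have the same dimension (see \cite[Chapter 8]{L}).

Let $I_G$ be the augmentation ideal of $kG$. For a subgroup $H$, let $I_H^G$ be the left ideal generated by the elements $h-1$ with $h\in H$. We say that $G$ is {\it $L^2$-subgroup rigid} if, for every finitely generated subgroup $H$, the $L^2$-closure of $I_H^G$ in $I_G$ is $I_K^G$ for some subgroup $K$.

This notion comes from a problem about free groups. A finitely generated subgroup $H$ of a free group is {\it compressed} if no subgroup containing $H$ has smaller rank. It is {\it inert} if the rank of $H\cap L$ is at most the rank of $L$ for every subgroup $L$. Dicks and Ventura \cite{DV} asked whether compressed subgroups, and retracts in particular, are inert. Ivanov \cite{I} studied a stronger form of inertia, in which one sums over double cosets. Antol\'\i n and Jaikin-Zapirain \cite{AJ} showed that this stronger form follows from a homological condition, called $L^2$-independence, and they settled the case of retracts. Jaikin-Zapirain \cite{J} then introduced $L^2$-subgroup rigidity, proved it for free groups, and deduced that all these conditions on $H$ are equivalent. His proof uses the ring theory of free group algebras. It leaves the problem of deciding which other groups are $L^2$-subgroup rigid.

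In this paper we show that all countable groups are. No assumption is made about torsion, orderability or the Atiyah conjecture.

\begin{theorem}\label{rigid}
Let $H$ be any subgroup of a countable group $G$. Let $K$ consist of those $g\in G$ such that every $1$-cocycle $G\to\ell^2(G)$ that vanishes on $H$ also vanishes at $g$. Then the $L^2$-closure of $I_H^G$ in $I_G$ is $I_K^G$. In particular $G$ is $L^2$-subgroup rigid.
\end{theorem}

The method also answers the question of Dicks and Ventura for every group that splits over finite subgroups. Suppose that $G$ acts without inversions on a countable tree $T$, and that the edge stabilizers are finite. If a subgroup $H$ contains an element that fixes no vertex, then $H$ has a unique minimal invariant subtree $T_H$, which is the union of the axes of such elements. If moreover $H\backslash T_H$ is finite, we call $H$ {\it tame} and put
\[
r(H)=\sum_{e\in H\backslash ET_H}\frac1{|H_e|}\;-\sum_{v\in H\backslash VT_H}\frac1{|H_v|},
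\]
where $1/\infty=0$. If every element of $H$ fixes a vertex, we also call $H$ tame, and put $r(H)=0$. Finitely generated subgroups are tame, and we will see that so is the intersection of two tame subgroups. If the action is free and $H\ne1$, then $r(H)+1$ is the rank of $H$.

In Section 3 we attach to a tame subgroup $H$ a space $\cf(H)$ of square summable flows on $T$, whose von Neumann dimension over $H$ is $r(H)$. Let $\rho(H)$ be the dimension over $G$ of the closed span of the translates of $\cf(H)$. Then $\rho(H)\le r(H)$, and we call $H$ {\it independent} if equality holds. For a free action this is the $L^2$-independence of \cite{AJ}.

\begin{theorem}\label{tree}
Let $G$ act on $T$ as above, and let $H$ be a tame subgroup. Then
\[
\rho(H)=\min\{\,r(L)\mid H\le L\le G,\ L\text{ tame}\,\}.
\]
Moreover the following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is independent.
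\item[(ii)] $\sum_{x\in L\backslash G/H} r(L\cap xHx^{-1})\le r(L)$ for every tame $L$.
\item[(iii)] $r(L\cap H)\le r(L)$ for every tame $L$.
\item[(iv)] $r(H)\le r(L)$ for every tame $L$ containing $H$.
\end{enumerate}
\end{theorem}

The vertex stabilizers here are arbitrary. In particular $\rho(H)$ is rational even if they are groups from which irrational von Neumann dimensions arise, such as those of \cite{G}.

For a free product of torsion-free groups, Theorem \ref{tree} becomes a statement about Kurosh rank. The {\it Kurosh rank} $\kappa(H)$ is the number of non-trivial vertex groups in the Kurosh decomposition of $H$, plus the rank of its free part. Define compressed and inert subgroups as before, with $\kappa$ in place of rank.

\begin{corollary}\label{kurosh}
Let $G=G_1*\dots*G_m*F$, where the $G_i$ are countable torsion-free groups and $F$ is free of finite rank. A subgroup of finite Kurosh rank is compressed if and only if it is inert. If a retraction of $G$ sends each $G_i$ into a conjugate of some $G_j$, then its image is inert. In particular, if each $G_i$ has property {\rm FA}, then every retract of $G$ is inert.
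\end{corollary}

The idea of the proofs is as follows. The subsets of a graph with finite coboundary are closed under intersection as well as addition, and much of the theory of structure trees rests on this fact \cite{DD}. We use functions with square summable coboundary instead. These correspond to $\ell^2$-cocycles \cite{BV}, and it is classical that they are closed under composition with Lipschitz maps \cite{So}. This non-linear operation cannot be seen in the module structure. It allows any linear relation that the functions satisfy to be broken into pieces, each supported on a set of points that the functions fail to separate.

Subgroups on which $\ell^2$-cocycles vanish were studied by Peterson and Thom \cite{PT}. Separation of points by $\ell^p$-cocycles was studied, on the boundary of a hyperbolic space, by Bourdon and Kleiner \cite{BK}. Square summable flows on trees were applied to intersections of subgroups by Mineyev \cite{M}, and our proof that (i) implies (ii) adapts the idea of \cite{AJ}. We do not use the results of \cite{J}, so the case of a free action gives a new proof of the theorem for free groups.

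The method is analytic, and says nothing about coefficients of positive characteristic. We also do not know whether, in an arbitrary one-ended group, a subgroup that is compressed with respect to the first $L^2$-Betti number must be $L^2$-independent.

\section{The closure}

Let $X$ be a non-empty countable $G$-set. Call $f:X\to\C$ a {\it Dirichlet function} if
\begin{equation}\label{dir}
\sum_{g\in G}|f(gx)-f(gy)|^2<\infty
\end{equation}
for all $x,y\in X$. These functions form a $G$-invariant vector space $\cd(X)$. If $f\in\cd(X)$ and $\lambda:\C\to\C$ is Lipschitz, then $\lambda\circ f\in\cd(X)$.

Write $x\approx y$ if $f(x)=f(y)$ for every $f\in\cd(X)$. This is a $G$-invariant equivalence relation, and we refer to its equivalence classes simply as {\it classes}.

\begin{lemma}\label{sep}
Let $Y$ be a finite subset of $X$ and let $C$ be a class. There is an $f\in\cd(X)$ that is $1$ on $Y\cap C$ and $0$ on $Y\setminus C$.
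\end{lemma}

\begin{proof}
We may assume that there is a point $x\in Y\cap C$. For each $y\in Y\setminus C$, the functions that agree at $x$ and $y$ form a proper subspace of $\cd(X)$. A complex vector space is not a finite union of proper subspaces. So there is an $f_0\in\cd(X)$ with $f_0(y)\neq f_0(x)$ for every $y\in Y\setminus C$. It is constant on $C$, as every Dirichlet function is. Take a Lipschitz map $\lambda$ that is $1$ at $f_0(x)$ and $0$ on the finite set $f_0(Y\setminus C)$, and put $f=\lambda\circ f_0$.
\end{proof}

Next we check that closures can be computed with $\ell^2(G)$ in place of $\cu(G)$.

\begin{lemma}\label{bounded}
Let $M$ be a countably generated left $kG$-module. Let $\theta:M\to\cu(G)$ be a homomorphism, and suppose $\theta(m)\ne0$. Then there is a homomorphism $\theta':M\to\ell^2(G)$ that vanishes on $\ker\theta$ and has $\theta'(m)\ne0$.
\end{lemma}

\begin{proof}
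The projection onto the kernel of the operator $\theta(m)$ has trace $1-\varepsilon$ for some $\varepsilon>0$. Let $m_1,m_2,\dots$ generate $M$. Choose a spectral projection $p_i$ of $|\theta(m_i)|$ such that $\theta(m_i)p_i\in\cn(G)$ and $\tr(1-p_i)<\varepsilon2^{-i}$. Let $p=\bigwedge_ip_i$, so that $\tr(p)>1-\varepsilon$. Then $\theta(m)p\ne0$, and $\theta(m_i)p\in\cn(G)$ for every $i$. Define $\theta'(n)=\theta(n)p$ for $n\in M$.
\end{proof}

Let $I_X$ be the kernel of the augmentation map $kX\to k$. It is spanned by the differences $x-y$. For $f\in\cd(X)$ and $m=\sum a_xx\in I_X$, put
\[
\theta_f(m)(g)=\sum_x a_xf(g^{-1}x)\qquad(g\in G).
\]
By \eqref{dir} we have $\theta_f(m)\in\ell^2(G)$, and $\theta_f:I_X\to\ell^2(G)$ is a homomorphism of $kG$-modules.

Every homomorphism $\theta:I_X\to\ell^2(G)$ arises in this way. Indeed, fix $x_0\in X$ and put $f(x)=\theta(x-x_0)(1)$. Then
\[
\theta(m)(g)=\theta(g^{-1}m)(1)=\sum_xa_xf(g^{-1}x),
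\]
and taking $m=x-y$ shows that $f$ satisfies \eqref{dir}.

By Lemma \ref{bounded}, therefore, $m=\sum a_xx$ lies in the $L^2$-closure of $0$ in $I_X$ if and only if $\theta_f(m)=0$ for every $f\in\cd(X)$. Since $\cd(X)$ is $G$-invariant, this holds if and only if
\begin{equation}\label{rel}
\sum_x a_xf(x)=0\quad\text{for every } f\in\cd(X).
\end{equation}
If the coefficients $a_x$ sum to zero over each class, then \eqref{rel} holds. Conversely, assume \eqref{rel} and apply Lemma \ref{sep} with $Y$ the support of $m$. We get $\sum_{x\in C}a_x=0$ for each class $C$. Thus, for every $X$,
\begin{equation}\label{closure}
\text{the $L^2$-closure of $0$ in $I_X$ is the kernel of } I_X\to I_{X/\approx}.
\end{equation}

Now take $X=G/H$. The natural map $I_G\to I_{G/H}$ is onto and has kernel $I_H^G$. Let $K'$ be the stabilizer of the class of the coset $H$. The action is transitive and $\approx$ is invariant, so $X/{\approx}$ is $G/K'$. By \eqref{closure}, the $L^2$-closure of $I_H^G$ is the kernel of $I_G\to I_{G/K'}$, which is $I_{K'}^G$.

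Finally, the $1$-cocycles $G\to\ell^2(G)$ that vanish on $H$ are the maps $g\mapsto\theta(g-1)$, where $\theta:I_G\to\ell^2(G)$ is a homomorphism that vanishes on $I_H^G$. So $g\in K$ if and only if $g-1\in I_{K'}^G$, that is, if and only if $g\in K'$. This proves Theorem \ref{rigid}.

\section{The tree}

Let $G$ act on $T$ as in the introduction. Let $V$ and $E$ be the sets of vertices and edges, and orient the edges $G$-invariantly. For a function $f$ on $V$, put $df(e)=f(e^+)-f(e^-)$. As $T$ is a tree, every function on $E$ has the form $df$.

We use the basic facts about actions on trees from \cite{S}, and the following facts about von Neumann dimension from \cite[Chapter 1]{L}.
\begin{itemize}
\item If $Q$ is a finite subgroup, then $\dim\ell^2(G/Q)=1/|Q|$.
\item Induction from a subgroup preserves dimension.
\item Only the zero Hilbert module has dimension $0$.
\item The dimension of the domain of a bounded equivariant map is the dimension of its kernel plus that of the closure of its image.
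\item The dimensions of a decreasing sequence of finite dimensional Hilbert modules tend to the dimension of their intersection.
\end{itemize}

If every element of $H$ fixes a vertex, put $\cf(H)=0$. Theorem \ref{tree} is trivial for such an $H$, once we know that $r$ is non-negative. So let $H$ be tame and contain an element that fixes no vertex.

Let $V_H$ be the set of vertices $v$ of $T_H$ for which $H_v$ is finite. Since $H\backslash T_H$ is finite, these vertices have bounded degree in $T_H$. We regard elements of $\ell^2(V_H)$ as functions on $VT_H$ that vanish off $V_H$. Then the coboundary is a bounded map
\[
d_H:\ell^2(V_H)\to\ell^2(ET_H).
\]
It is injective, because $T_H$ is infinite and connected. Let $\cf(H)$ be the orthogonal complement of its image in $\ell^2(ET_H)$, regarded as a subspace of $\ell^2(E)$. Thus $\cf(H)$ consists of the square summable functions on $E$ that are supported on $T_H$ and have net flow zero at each vertex of $V_H$. Its dimension over $H$ is
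\[
\dim\ell^2(ET_H)-\dim\ell^2(V_H)=r(H).
\]
In particular $r(H)\ge0$. If $J\le H$ is tame and $\cf(J)\ne0$, then $T_J\subseteq T_H$ and $V_H\cap VT_J\subseteq V_J$. So for all tame subgroups
\begin{equation}\label{mono}
J\le H\quad\text{implies}\quad\cf(J)\subseteq\cf(H).
\end{equation}

For a coset $c=gH$ write $T_c=gT_H$, $V_c=gV_H$ and $\cf_c=g\cf(H)$. Let $e_1,\dots,e_s$ represent the $H$-orbits of edges of $T_H$. If an edge $e$ lies in $T_c$, then $c$ contains an element $g$ with $ge_i=e$ for some $i$. Hence each edge lies in at most $\mu=\sum_i|G_{e_i}|$ of the trees $T_c$. It follows that addition defines a bounded equivariant map
\[
\sigma_H:W_H=\bigoplus_{c\in G/H}\cf_c\longrightarrow\ell^2(E),\qquad (w_c)\mapsto\sum_cw_c .
\]
The Hilbert module $W_H$ is induced from $\cf(H)$, so it has dimension $r(H)$. Let $Z_H$ be the closure of the image of $\sigma_H$. By definition $\rho(H)=\dim Z_H$. So $\rho(H)\le r(H)$, and $H$ is independent if and only if $\sigma_H$ is injective.

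We will apply Section 2 to the $G$-set
\[
X_H=V\sqcup G/H.
\]
A function $f$ on $X_H$ has a value at each vertex and a value $f(c)$ at each coset. The first two lemmas relate $\cd(X_H)$ to the orthogonal complement of $Z_H$.

\begin{lemma}\label{restrict}
Let $f\in\cd(X_H)$. Then $\sum_c\sum_{e\in ET_c}|df(e)|^2<\infty$. For each coset $c$, the restriction of $f-f(c)$ to $VT_c$ lies in $\ell^2(V_c)$. In particular, the restriction of $df$ to $T_c$ is orthogonal to $\cf_c$.
\end{lemma}

\begin{proof}
The double sum is at most $\sum_i\sum_{g\in G}|df(ge_i)|^2$, which is finite by \eqref{dir}. Now let $v$ be a vertex of $T_H$. Applying \eqref{dir} to the points $v$ and $H$ of $X_H$, and keeping only the terms with $g\in c$, gives
\[
\sum_{g\in c}|f(gv)-f(c)|^2<\infty .
\]
Each vertex $gv$ occurs $|H_v|$ times in this sum, so the terms are zero if $H_v$ is infinite. There are finitely many $H$-orbits of vertices $v$, and the second assertion follows. The third follows from the definition of $\cf_c$.
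\end{proof}

\begin{lemma}\label{dense}
Let $P$ be the orthogonal complement of $Z_H$ in $\ell^2(E)$. The elements of $P$ of the form $df$, with $f\in\cd(X_H)$, are dense in $P$.
\end{lemma}

\begin{proof}
Put $A=\bigoplus_c\ell^2(V_c)$ and $B=\bigoplus_c\ell^2(ET_c)$. Let $\delta:A\to B$ be the direct sum of the coboundary maps, so that $\ker\delta^*=W_H$. Let $R:\ell^2(E)\to B$ be the bounded map given by restriction to the trees $T_c$. If $\alpha\in P$, then $R\alpha$ is orthogonal to $W_H$.

For $\varepsilon>0$, let $B_\varepsilon$ be the spectral subspace of $\delta\delta^*$ for the open interval $(0,\varepsilon)$. Since $B$ has finite dimension, $\dim B_\varepsilon\to0$ as $\varepsilon\to0$. Put
\[
P_\varepsilon=\{\alpha\in P\mid R\alpha\perp B_\varepsilon\}.
\]
The orthogonal complement of $P_\varepsilon$ in $P$ maps injectively to $B_\varepsilon$, so its dimension also tends to $0$. Hence the union of the $P_\varepsilon$ is dense in $P$.

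Let $\alpha\in P_\varepsilon$. Then $R\alpha$ lies in the spectral subspace for $[\varepsilon,\infty)$, on which $\delta\delta^*$ is invertible. So $R\alpha=\delta\xi$ for some $\xi=(\xi_c)\in A$. Choose $f$ on $V$ with $df=\alpha$. On $T_c$ the function $f-\xi_c$ is constant, and we define $f(c)$ to be this constant.

It remains to check \eqref{dir}. The pairs $(x,y)$ for which it holds form a $G$-invariant equivalence relation on $X_H$. So it is enough to check it for the two ends of each edge $e$, and for one pair $(v,H)$ with $v\in VT_H$. In the first case the sum is at most $|G_e|\,\|\alpha\|^2$. In the second it is $\sum_g|\xi_{gH}(gv)|^2$. This is zero if $H_v$ is infinite, and is at most $|H_v|\,\|\xi\|^2$ otherwise.
\end{proof}

The next lemma is the main step. It says that a relation between flows on the trees $T_c$ breaks up according to the classes of $X_H$.

\begin{lemma}\label{split}
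Let $(w_c)\in\ker\sigma_H$ and let $C$ be a class of $X_H$. Then $\sum_{c\in C\cap G/H}w_c=0$.
\end{lemma}

\begin{proof}
Fix an edge $e_0$. Let $u$ be the characteristic function of the set of vertices on the same side of $e_0$ as $e_0^+$. Then $du$ is $1$ at $e_0$ and $0$ elsewhere.

Let $f\in\cd(X_H)$. For $e\ne e_0$ we have $|d(uf)(e)|\le|df(e)|$. So by Lemma \ref{restrict} and the Cauchy--Schwarz inequality, the series
\[
\sum_c\sum_{e\in ET_c}d(uf)(e)\,\overline{w_c(e)}
\]
converges absolutely. Summing first over $c$ shows that its value is $0$.

Now sum first over $e$. On $T_c$ we have
\[
uf=f(c)\,u+u\cdot(f-f(c)).
\]
By Lemma \ref{restrict} the second term lies in $\ell^2(V_c)$, so its coboundary is orthogonal to $w_c$. The first term contributes $f(c)\,\overline{w_c(e_0)}$. Therefore
\[
\sum_c f(c)\,\overline{w_c(e_0)}=0\quad\text{for every }f\in\cd(X_H).
\]
Only the finitely many cosets $c$ with $e_0\in ET_c$ contribute. By Lemma \ref{sep} we can choose $f$ to be $1$ on those that lie in $C$ and $0$ on the others. This gives the required equality at $e_0$, and $e_0$ was arbitrary.
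\end{proof}

We can now construct the subgroup that attains the minimum in Theorem \ref{tree}. Restrict the relation $\approx$ of $X_H$ to $G/H$. Its classes are then the fibres of $G/H\to G/K$ for some subgroup $K$ containing $H$. Consider the $K$-invariant forest
\[
\Phi=\bigcup_{g\in K}gT_H .
\]
Let $S$ be the component of $\Phi$ that contains $T_H$, and let $L$ be the stabilizer of $S$ in $K$. Then $H\le L\le K$. If $g\in K$ and $gT_H\subseteq S$, then $gS=S$. So $S$ is the union of the trees $gT_H$ with $g\in L$. It follows that $L\backslash S$ is finite, and that $S$ is a union of axes of elements of $L$. Thus $S=T_L$ and $L$ is tame.

Every $f\in\cd(X_H)$ is constant on the fibres of $G/H\to G/K$, and so factors through the equivariant surjection $X_H\to X_L$. A function on $X_L$ satisfies \eqref{dir} if and only if its pullback to $X_H$ does. We may therefore identify
\begin{equation}\label{same}
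\cd(X_H)=\cd(X_L).
\end{equation}

We claim first that $Z_H=Z_L$. By \eqref{mono} we have $Z_H\subseteq Z_L$. By Lemma \ref{dense}, a dense subset of $Z_H^\perp$ consists of elements $df$ with $f\in\cd(X_H)$. By \eqref{same} and Lemma \ref{restrict}, applied to $L$, each of these is orthogonal to every translate of $\cf(L)$. Hence $Z_H^\perp\subseteq Z_L^\perp$, which proves the claim.

We claim next that $L$ is independent. By \eqref{same}, the classes of $X_L$ meet $G/L$ in the fibres of $G/L\to G/K$. Let $(w_c)\in\ker\sigma_L$. By Lemma \ref{split}, applied to $L$, the $w_c$ sum to zero over each fibre. But the trees that belong to the cosets in the fibre over $gK$ are distinct components of $g\Phi$. So the $w_c$ in one fibre have disjoint supports, and each of them is zero.

The two claims give $\rho(H)=\rho(L)=r(L)$. If $L'$ is any tame subgroup containing $H$, then $Z_H\subseteq Z_{L'}$ by \eqref{mono}, and so $\rho(H)\le\rho(L')\le r(L')$. This proves the formula in Theorem \ref{tree}. It also shows that (iv) implies (i), since (iv) gives $r(H)\le r(L)=\rho(H)$.

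From now on $L$ denotes an arbitrary tame subgroup. We check that $J=L\cap H$ is tame. We may assume that $J$ contains an element that fixes no vertex, so that $T_J\subseteq T_L\cap T_H$. Fix an edge $e$ of $T_L$. If $g\in L$ and $ge$ lies in $T_H$, then $g^{-1}H$ is one of the at most $\mu$ cosets $c$ with $e\in ET_c$. If $g$ and $g'$ give the same coset, then $g'g^{-1}\in J$. So the edges of $Le$ that lie in $T_H$ fall into at most $\mu$ orbits under $J$. As $L\backslash T_L$ is finite, so is $J\backslash T_J$.

Now assume (i). Let $x$ run through representatives for $L\backslash G/H$, and put $J_x=L\cap xHx^{-1}$. By \eqref{mono} we have $\cf(J_x)\subseteq\cf(L)\cap\cf_{xH}$. As $x$ varies and $g$ runs through representatives for $L/J_x$, the cosets $gxH$ are distinct. Hence
\[
\bigoplus_x\ \bigoplus_{g\in L/J_x}g\cf(J_x)
\]
is a closed $L$-invariant subspace of $W_H$. Its dimension over $L$ is $\sum_xr(J_x)$. The map $\sigma_H$ sends it injectively into $\cf(L)$, which has dimension $r(L)$. This is (ii). Since $r$ is non-negative, (ii) implies (iii), and (iv) is a special case of (iii). The proof of Theorem \ref{tree} is complete.

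To deduce Corollary \ref{kurosh}, let $T$ be the Bass--Serre tree of the free product. Its edge stabilizers are trivial, and its vertex stabilizers are trivial or infinite. The tame subgroups are those of finite Kurosh rank.

Let $H$ be tame and fix no vertex. Suppose that $H\backslash T_H$ has $a$ edges and $b$ vertices, and that $p$ of its vertex groups are non-trivial. Then
\[
r(H)=a-(b-p),\qquad \kappa(H)=p+(a-b+1).
\]
So $r(H)=\kappa(H)-1$. This also holds if $H$ is non-trivial and fixes a vertex. The first assertion of the corollary is therefore the equivalence of (iii) and (iv).

Let $\pi:G\to H$ be a retraction such that each $\pi(G_i)$ fixes a vertex of $T$. This condition is automatic if $G_i$ has property FA. The group $H$ is generated by finitely many elements together with finitely many subgroups that fix vertices, so it is tame.

Let $L\ge H$ have Kurosh decomposition $L_1*\dots*L_p*F'$, where $F'$ is free of rank $q$. Then $\pi$ maps $L$ onto $H$, and each $\pi(L_j)$ is trivial or is conjugate in $H$ into a vertex group of the Kurosh decomposition of $H$. Factor out the normal closure of these vertex groups, of which there are at most $p$. The quotient of $H$ is a free product of at least $\kappa(H)-p$ non-trivial groups, and it is generated by the image of $F'$. By Grushko's theorem $\kappa(H)-p\le q$, that is, $\kappa(H)\le\kappa(L)$. Thus $H$ is compressed, and so it is inert. This proves Corollary \ref{kurosh}.

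\end{document}
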